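\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\pf}[1]{\medskip\noindent\underline{Proof of #1.}\nopagebreak\par}

\title[Detecting virtual fibers is PSPACE-complete.]{Detecting virtual fibers in a closed hyperbolic 3-manifold is PSPACE-complete.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed orientable $\pi_1$-injective surface in a closed hyperbolic 3-manifold is either quasi-Fuchsian or a fiber of some finite cover. We prove that, for every fixed closed orientable hyperbolic 3-manifold $M$, deciding which case occurs is PSPACE-complete. Hence, unless $\mathrm{NP}=\mathrm{PSPACE}$, neither property can always be certified in polynomial time. Deciding whether two such surfaces are homotopic up to reparametrization is also PSPACE-complete. In particular, quasiconvexity and conjugacy of finitely generated subgroups are PSPACE-hard problems in the fundamental group of every such manifold.
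\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed, connected, oriented hyperbolic 3-manifold, with fundamental group $\Gamma$. Agol \cite{Agol} proved Thurston's conjecture that some finite cover of $M$ fibers over the circle. This leaves the problem of recognizing the fibers. By work of Thurston and Bonahon \cite{ThNotes,Bon}, a closed orientable $\pi_1$-injective surface in $M$ is of exactly one of two types. Either it is \textbf{quasi-Fuchsian}, which means that its group is quasiconvex in $\Gamma$, or it is a \textbf{virtual fiber}, which means that up to homotopy it lifts to the fiber of a fibration of a finite cover.

Several criteria help to separate the two types. Cooper, Long and Reid \cite{CLR} gave a dynamical one for surfaces transverse to a suspension flow. Following Lackenby \cite{Lac} and Maher \cite{Mah}, Renard \cite{Ren} showed that an incompressible surface is a fiber as soon as it lifts to a cover whose degree is very large compared to the Heegaard genus of the complement of the lift. Her proof sweeps out a long product region and waits until a pattern of fundamental domains occurs twice. The number of possible patterns is at least exponential in the genus, and one may ask whether some other criterion avoids such a long search.

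This article shows that none does, under the usual assumptions of complexity theory, by determining the exact complexity of the problem.

\begin{df}
Fix a finite generating set of $\Gamma$. A \textbf{surface word} is a list $u=(u_1,\dots,u_{2g})$ of words in the generators, with $g\geq 2$, which are the images of the standard generators of the closed orientable surface group of genus $g$ under an injective homomorphism to $\Gamma$. We write $|u|$ for its total length and $H(u)$ for the subgroup it generates.
\end{df}

The input of our decision problems is promised to consist of surface words: an algorithm is not required to test injectivity. Recall that PSPACE is the class of problems which can be solved with a polynomial amount of memory. It contains NP and the whole polynomial hierarchy. Hardness always refers to polynomial-time many-one reductions.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $M$ be any closed, connected, oriented hyperbolic 3-manifold. The problem of deciding whether a surface word in $\pi_1M$ represents a virtual fiber is PSPACE-complete.}
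\medskip

The manifold is not part of the input. Thus each hyperbolic 3-manifold, however small, contains surfaces whose geometric type records the outcome of an arbitrary polynomial-space computation.

\begin{cor}\label{cor-cert}
Let $M$ be as in Theorem A. If $\mathrm{P}\neq\mathrm{PSPACE}$, no polynomial-time algorithm recognizes the virtual fibers of $M$. If $\mathrm{NP}\neq\mathrm{PSPACE}$, neither the virtual fibers nor the quasi-Fuchsian surfaces of $M$ admit certificates which can be checked in time polynomial in $|u|$.
\end{cor}

Two $\pi_1$-injective surfaces are homotopic up to reparametrization exactly when their groups are conjugate. The same methods apply to this question.

\begin{thm}\label{thm-conj}
Let $M$ be as in Theorem A. The problem of deciding, for two surface words $u$ and $u'$, whether $H(u)$ and $H(u')$ are conjugate in $\Gamma$ is PSPACE-complete.
\end{thm}

\begin{cor}\label{cor-groups}
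Let $M$ be as in Theorem A. For subgroups of $\Gamma$ given by finite lists of generators, it is PSPACE-hard to decide whether a subgroup is quasiconvex, whether two subgroups are conjugate, and whether two subgroups have commensurable conjugates.
\end{cor}

In a free group, by contrast, finitely generated subgroups are all quasiconvex, and their conjugacy is decided in polynomial time by Stallings foldings \cite{StaFold}.

The problem of Theorem A was known to be decidable: one can run Kapovich's partial algorithm for quasiconvexity \cite{Kap} while searching through the fibrations of the finite covers. See also Friedl and Wilton \cite{FW} for the membership problem, and Biringer \cite{Bir} for a finiteness theorem for subgroups of bounded rank. We know of no earlier lower bound for its complexity. In the hardness theorems of Agol, Hass and Thurston \cite{AHT} and of Kuperberg and Samperton \cite{KS}, which concern NP and $\#$P, the computation is built into a manifold which varies with the input. A PSPACE-complete problem of a different nature, the purity of subgroups of free groups, was found by Birget, Margolis, Meakin and Weil \cite{BMMW}.

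For the lower bound we build a cover of $M$ whose sheets are indexed by a state and a time. The surface at time zero has polynomial size, although the cover repeats itself only after exponential time. Time defines a cohomology class in a closed fibered cone, and this class lies on the boundary of the cone exactly when the computation accepts. On the side of complexity theory we use Barrington's theorem \cite{Bar} and the description of PSPACE by long products of permutations, due to Cai and Furst \cite{CF}. The idea of driving such a product by the residues of a counter is that of G\"oller and Lohrey \cite{GL}. Our upper bound is a version, with little memory, of the recurrence argument of Thurston and Canary \cite{Can}, in the combinatorial form given to it by Maher and Renard.

\begin{rmq}
The upper bounds are proved for surface subgroups only; Corollary \ref{cor-groups} asserts hardness and not completeness. Our results give no bound on the degree of the smallest fibered cover of $M$.
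\end{rmq}

\noindent\textbf{Outline of the paper:} Section \ref{s-back} collects the facts we need about fibered cones, separability and simplicial surfaces. In Section \ref{s-main} we deduce Theorem A and Corollary \ref{cor-cert} from three propositions, which are then proved in turn. Section \ref{s-conj} contains the proofs of Theorem \ref{thm-conj} and Corollary \ref{cor-groups}.

\section{Background on fibered cones and surface subgroups.}\label{s-back}

Let $N$ be a closed oriented hyperbolic 3-manifold with a fibration over the circle. We identify $H^1(N;\R)$ with $H_2(N;\R)$ and write $\|\cdot\|$ for the Thurston norm, which is a genuine norm here. Let $e$ be the linear form given by minus the Euler class of the tangent planes to the fibers.

By Thurston \cite{ThNorm}, one has $e\leq\|\cdot\|$, and equality holds exactly on the closed cone $\cone$ over a top-dimensional face of the unit ball. This cone is rational and polyhedral, and the class of the fibration lies in its interior. The integral classes in the interior of $\cone$ are fibered, and those on its boundary are not. By Fried \cite{Fr1,Fr2}, a class lies in the interior of $\cone$ if and only if it is positive on every closed orbit of the pseudo-Anosov suspension flow.

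A finite cover of $N$ will always carry the lifted fibration and flow, and we keep the letters $e$ and $\cone$ for it. We write $\phi\preceq\phi'$ when $\phi'-\phi\in\cone$.

\begin{df}
A closed, oriented, embedded surface $S\subset N$ without sphere components is \textbf{tight} if $-\chi(S)=e(S)$.
\end{df}

\begin{lm}\label{lm-tight}
\begin{enumerate}
\item Each component $\Sigma$ of a tight surface is tight and has its class in $\cone$. This class is non-zero if and only if $\chi(\Sigma)<0$, and then $\Sigma$ is $\pi_1$-injective.
\item The preimage of a tight surface in a finite cover is tight.
\item If two tight surfaces meet transversely, in curves which are essential in both, then their oriented cut-and-paste sum is tight.
\end{enumerate}
\end{lm}

\pf{Lemma \ref{lm-tight}}
Each component satisfies $-\chi(\Sigma)\geq\|\Sigma\|\geq e(\Sigma)$. Summing over the components shows that all these are equalities. If $\chi(\Sigma)<0$, a compression would give a homologous surface of smaller complexity, so $\Sigma$ is incompressible. This proves (1). Both $\chi$ and $e$ are multiplicative under covers and additive under oriented sums. In (3), a sphere component of the sum would contain a disc of one of the two surfaces bounded by an intersection curve, and there is no such disc.\qed

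\begin{lm}\label{lm-kernel}
Let $\phi$ be a non-zero integral class on the boundary of $\cone$. Every closed orientable surface subgroup of $\ker\phi$ is quasi-Fuchsian.
\end{lm}

\pf{Lemma \ref{lm-kernel}}
Otherwise the subgroup is the fiber group of a finite cover $N'$. The pull-back of $\phi$ is then a non-zero multiple of the class of that fibration, so $\ker\phi\cap\pi_1N'$ is finitely generated. Hence $\ker\phi$ is finitely generated, and $\phi$ is fibered by Stallings' theorem \cite{StaFib}. This is a contradiction.\qed

\medskip
Quasiconvex subgroups of a closed hyperbolic 3-manifold group are separable \cite{Agol,HW}. A theorem of Minasyan \cite[Theorem 1.1]{Min} therefore gives the following.

\begin{thm}\label{thm-sep}
In the fundamental group of a closed hyperbolic 3-manifold, any product of finitely many cosets of quasiconvex subgroups is closed in the profinite topology.
\end{thm}

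Finally, a \textbf{simplicial hyperbolic surface} is a map from a closed triangulated surface $\Sigma$ to a hyperbolic 3-manifold which sends the faces to geodesic triangles, with angle sum at least $2\pi$ at each vertex. The induced metric on $\Sigma$ is locally CAT$(-1)$ and has area at most $2\pi|\chi(\Sigma)|$, and the map is 1-Lipschitz for it. The surface is \textbf{useful} if the triangulation has a single vertex and one edge is sent to a closed geodesic. We need Canary's interpolation theorem \cite[\S5--6]{Can}.

\begin{thm}\label{thm-canary}
Two homotopic $\pi_1$-injective useful simplicial hyperbolic surfaces in a closed hyperbolic 3-manifold are joined by a continuous family of simplicial hyperbolic surfaces. The same holds for two such surfaces in the cover associated to their fundamental group.
\end{thm}

\section{Recognizing a virtual fiber.}\label{s-main}

\subsection{Main theorem.}

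The computations which we simulate take the following form.

\begin{df}
A \textbf{clock system} consists of a finite set $D$, two distinct elements $o,f\in D$, and three permutations $r,\sigma,c$ of $D$, such that all three fix $o$, and $r$ and $\sigma$ fix $f$. Put $\sigma_n=r^n\sigma r^{-n}$. A \textbf{trajectory} is a sequence $p=(p_n)_{n\in\Z}$ in $D\setminus\{o\}$ with
$$p_{n+1}=c(\sigma_n(p_n)).$$
\end{df}

A trajectory is determined by any one of its terms, together with the index of that term. It is periodic, because the recursion is a permutation of the finite set of pairs $(p_n,\ n\bmod\operatorname{ord}r)$. A visit to $f$ will signal acceptance.

The proof of Theorem A rests on three propositions.

\medskip
\noindent\textbf{Proposition B (of Clocks).} \emph{Fix an integer $h\geq1$. From a quantified Boolean formula $\Psi$ one can compute in polynomial time a clock system, an element $d\in D\setminus\{o\}$, and an integer $n_1\in h\Z$ written in binary, with the following properties. Let $p$ and $p'$ be the trajectories with $p_0=d$ and $p'_{n_1}=d$.}
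\begin{enumerate}
\item \emph{The trajectory $p'$ never visits $f$.}
\item \emph{If $\Psi$ is false, then $p=p'$.}
\item \emph{If $\Psi$ is true, then $p_n=f$ for some $n\in h\Z$.}
\end{enumerate}

\medskip
\noindent\textbf{Proposition C (of Level Surfaces).} \emph{There are an integer $h\geq1$ and a polynomial-time algorithm, both depending only on $M$, with the following properties. The input is a clock system, an integer $m\in h\Z$ written in binary, and the term $p_m$ of a trajectory $p$. The output is a surface word $u(p,m)$.}
\begin{enumerate}
\item \emph{If $p$ never visits $f$, then $u(p,m)$ represents a virtual fiber, and the conjugacy class of $H(u(p,m))$ does not depend on $m$.}
\item \emph{If $p_n=f$ for some $n\in h\Z$, then $u(p,m)$ represents a quasi-Fuchsian surface.}
\end{enumerate}

\medskip
\noindent\textbf{Proposition D (of Patterns).} \emph{Whether a surface word $u$ represents a virtual fiber can be decided in space polynomial in $|u|$.}

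\pf{Theorem A}
The problem is in PSPACE by Proposition D. Take $h$ from Proposition C and apply Proposition B to a formula $\Psi$. The surface word $u(p,0)$ is computed in polynomial time, and it represents a virtual fiber if and only if $\Psi$ is false. The truth of quantified Boolean formulas is PSPACE-complete \cite{SM}, and PSPACE is closed under complements. So the problem is PSPACE-hard.\qed

\pf{Corollary \ref{cor-cert}}
The reduction always produces a genuine surface word. An algorithm for virtual fibers would therefore decide quantified Boolean formulas. Certificates for either type of surface would give certificates for the false formulas or for the true ones, and each of these two sets is PSPACE-complete.\qed

\subsection{Proof of Proposition B: from formulas to clocks.}

In this subsection, the letters of a word in permutations act in order from left to right.

\subsubsection{A long product.}
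We may assume that $\Psi=\exists z_1\forall z_2\cdots\forall z_\nu\,\varphi(z_1,\dots,z_\nu)$, with $\nu$ even and $\varphi$ in conjunctive normal form. For a binary string $z$, put $\epsilon(z)=\varphi(z)$ if $z$ has length $\nu$, and $\epsilon(z)=1-\epsilon(z0)\epsilon(z1)$ if it is shorter. Then $\epsilon:=\epsilon(\emptyset)$ is the truth value of $\Psi$.

For each 5-cycle $\kappa$ of $\{0,\dots,4\}$, choose as in \cite{Bar} two 5-cycles with $\kappa'\kappa''\kappa'^{-1}\kappa''^{-1}=\kappa^{-1}$. Define words $\omega(z,\kappa)$ of length $8^{\nu-|z|}$ as follows. If $|z|=\nu$, the word is the single letter $\kappa^{\varphi(z)}$. Otherwise it is
$$\omega(z0,\kappa')\ \omega(z1,\kappa'')\ \omega(z0,\kappa'^{-1})\ \omega(z1,\kappa''^{-1})\ \kappa,$$
followed by enough identity letters. By induction, the product of $\omega(z,\kappa)$ is $\kappa^{\epsilon(z)}$.

Put $R=8^\nu$. Let $P$ be the product of the first $3\nu+2$ primes which do not divide $2h$, so that $P>2R+1$. Let $\kappa=(0\,1\,2\,3\,4)$ and $\theta=(1\,5\,2\,3\,4)$. Define a $P$-periodic sequence $(\pi_j)_{j\in\Z}$ of permutations of $\{0,\dots,5\}$ by letting $\pi_0\pi_1\cdots\pi_{P-1}$ be the word
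$$\omega(\emptyset,\kappa)\ \theta\ \omega(\emptyset,\kappa^{-1}),$$
followed by identity letters. Thus $\pi_R=\theta$.

Let $s$ and $s'$ be the solutions of $s_{j+1}=\pi_j(s_j)$ with $s_0=0$ and $s'_R=0$. Since $\theta$ fixes $0$, the sequence $s'$ stays in $\{0,\dots,4\}$ and has period $P$. We have $s_R=\epsilon$. So $s=s'$ if $\Psi$ is false. If $\Psi$ is true, then $s_{R+1}=5$, and $s_j\neq5$ for $0\leq j\leq R$.

\subsubsection{Reading the letters from residues.}
Encode $j$ by the bits ``$j\equiv i\bmod q$'', where $q$ runs over the prime factors of $P$ and $i\in\Z/q$. We claim that $\pi_j$ is computed from these bits by circuits of logarithmic depth and bounded fan-in, which can be built in polynomial time.

Indeed, the binary expansion of $j\bmod P$ is obtained from the Chinese remainder formula. One adds $3\nu+2$ numbers taken from precomputed tables, and subtracts the right multiple of $P$ by comparing with all the candidates in parallel; see \cite{BCH}. A letter of $\omega(\emptyset,\kappa^{\pm1})$ is then found from the octal digits of its position. A fixed finite automaton reads these digits and follows the recursive definition of $\omega$, and the formula $\varphi$ is evaluated on their parities. Each of these operations has logarithmic depth.

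Barrington's theorem \cite{Bar} converts a circuit of depth $\delta$, and a given 5-cycle, into a list of at most $4^\delta$ instructions. Each instruction is a permutation depending on one input bit. Their product is the 5-cycle if the circuit accepts, and the identity otherwise. Apply this to the test ``$\pi_j=\pi$'' for each 5-cycle $\pi$ of $\{0,\dots,5\}$, and concatenate the lists. We obtain in polynomial time primes $q_l$ dividing $P$ and maps $I_l:\Z/q_l\to\operatorname{Sym}\{0,\dots,5\}$, for $0\leq l<L$, such that
$$\pi_j=I_0(j)\,I_1(j)\cdots I_{L-1}(j)\qquad\text{for all }j.$$
After adding trivial instructions, $L$ is $h$ times a power of $2$. In particular $2L$ is invertible modulo each $q_l$.

\subsubsection{The clock system.}
The set $D$ consists of $o$, of the pairs $(k,s)$, and of the triples $(k,s,i)$. Here $k\in\Z/2L$ and $0\leq s\leq5$, and $i\in\Z/q_l$ when $k$ is $2l$ or $2l+1$. Put $f=(0,5)$ and $d=(0,0)$.

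The permutation $r$ adds $1$ to the last coordinate of each triple. The permutation $\sigma$ exchanges $(k,s)$ with $(k,s,0)$ for every pair other than $f$. Both fix all other elements. The permutation $c$ fixes $o$ and is given by
\begin{align*}
(k,s)&\longmapsto(k+1,s),\\
(2l,s,i)&\longmapsto\Bigl(2l+1,\ I_l\bigl(\tfrac{i-2l}{2L}\bigr)(s),\ i+1\Bigr),\\
(2l+1,s,i)&\longmapsto(2l,s,i).
\end{align*}

Suppose that $n=2Lj+2l$ and $p_n=(2l,s)\neq f$. Then $\sigma_n(p_n)=(2l,s,n)$, so
$$p_{n+1}=(2l+1,\ I_l(j)(s),\ n+1),\qquad p_{n+2}=(2l+2,\ I_l(j)(s)).$$
Therefore, until it meets $f$, a trajectory applies $\pi_j$ to its second coordinate between the times $2Lj$ and $2L(j+1)$.

Take $n_1=2LR$. The trajectory $p'$ follows $s'$, so it avoids $f$ after time $n_1$, and hence at all times by periodicity. If $\Psi$ is false, then $p_{n_1}=d$ and $p=p'$. If $\Psi$ is true, then $p_{2L(R+1)}=f$. Since $h$ divides $L$, this proves Proposition B.\qed

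\subsection{Proof of Proposition C: from clocks to surfaces.}

\subsubsection{A configuration of surfaces in a finite cover.}
The following construction is made once and for all. It does not depend on the clock system.

\begin{lm}\label{lm-config}
There is a fibered finite cover $M'$ of $M$ containing tight surfaces $A$, $A'$, $B$, $B'$, unions of components
$$V\subset A,\qquad W\subset A',\qquad X\subset B',\qquad Y\subset B,$$
and two loops $\gamma,\lambda$ based at a point $*$ off these surfaces, with the following properties.
\begin{enumerate}
\item The surfaces $A$ and $A'$ are two regular fibers of a map to the circle, and so are $B$ and $B'$. The class $[A]+[B]$ is in the interior of $\cone$. The surfaces $A\cup A'$ and $B\cup B'$ meet transversely, in curves which are essential in both.
\item $X\cap A\subset V$, \ $X\cap A'\subset W$, \ $V\cap B\subset Y$, \ and \ $Y\cap W=\emptyset$.
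\item Cut $M'$ along $A\cup A'$ into the part $M^+$ going from $A$ to $A'$ and the part $M^-$ going from $A'$ to $A$. The loop $\gamma$ lies in $M^-$ and is freely homotopic to a closed orbit. It first crosses $B'$, only in $X$ and with algebraic count $1$. It then crosses $B$, only in $Y$ and with algebraic count $1$.
\item The loop $\lambda$ is disjoint from $B\cup B'$, and $h:=\lambda\cdot A$ is positive.
\end{enumerate}
\end{lm}

\pf{Lemma \ref{lm-config}}
By \cite{Agol}, $M$ has a fibered finite cover $M_0$ with $b_1(M_0)\geq2$. A rational 2-plane through the interior of $\cone$ meets the boundary of $\cone$ in two rays. Let $\alpha$ and $\beta$ be their primitive integral generators. Then $\alpha+\beta$ is interior. By Fried's theorem some closed orbit $\gamma_0$ has $\alpha(\gamma_0)=0$, and so $\beta(\gamma_0)>0$.

Represent $\alpha$ and $\beta$ by norm-minimizing surfaces $A_0$ and $B_0$ without sphere or torus components. They are tight and incompressible. After an isotopy they meet transversely in curves which are essential in both. We also perturb $\gamma_0$ to be transverse to them. Write $A_0$ and $B_0$ as the fibers over $0$ of two maps $M_0\to\R/\Z$, and lift these maps to Lipschitz functions $a,b:\HH\to\R$.

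We call \textbf{walls} the components of the preimages of $A_0$ and of $B_0$ in $\HH$. By Lemma \ref{lm-kernel}, their stabilizers are quasiconvex. So the walls, and the lifts of $\gamma_0$, are quasiconvex subsets of $\HH$ with a uniform constant.

Let $k$ be a large multiple of $8\beta(\gamma_0)$, and let $G_1$ be the kernel of $(\alpha,\beta)$ modulo $k$. In $\HH/G_1$, and in all its covers, define $A$, $A'$, $B$, $B'$ by the congruences
$$a\equiv0,\qquad a\equiv k/2,\qquad b\equiv0,\qquad b\equiv k/2\pmod k.$$
Property (1) holds in every finite cover of $\HH/G_1$.

As $\alpha$ is primitive and $\alpha(\gamma_0)=0$, some lift $\ell\subset\HH$ of $\gamma_0$ satisfies $|a-3k/4|\leq C_0$ everywhere, with $C_0$ independent of $k$. We may also assume that $b$ never drops by more than $C_0$ along $\ell$. Let $g\in G_1$ be the translation of $\ell$ by $k/\beta(\gamma_0)$ periods, so that $\beta(g)=k$. Consider the following families of walls, all invariant under $g$:
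\begin{itemize}
\item $\mathcal X$, the walls of $B'$ which meet $\ell$;
\item $\mathcal V$, the walls of $A$ which meet a member of $\mathcal X$;
\item $\mathcal W$, the walls of $A'$ which meet a member of $\mathcal X$;
\item $\mathcal Y$, the walls of $B$ which meet $\ell$ or a member of $\mathcal V$.
\end{itemize}

\medskip
\noindent\textbf{Claim.} \emph{If $k$ is large, no member of $\mathcal Y$ meets a member of $\mathcal W$.}

\pf{the claim}
Suppose that $\wt Y\in\mathcal Y$ meets $\wt W\in\mathcal W$. Choose $z'\in\wt W\cap\wt X'$ with $\wt X'\in\mathcal X$. If $\wt Y$ meets some $\wt V\in\mathcal V$, choose $z\in\wt V\cap\wt X$ with $\wt X\in\mathcal X$. Otherwise choose $z\in\wt Y\cap\ell$, and omit $\wt V$ and $\wt X$ below.

Geodesic quadrilaterals are thin. So there is a constant $C_1$, independent of $k$, such that the segment $[z,z']$ lies in the $C_1$-neighborhood of each of the two sets
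$$\wt X\cup\ell\cup\wt X'\qquad\text{and}\qquad\wt V\cup\wt Y\cup\wt W.$$
Modulo $k$, we have $a(z')\equiv k/2$, while $a(z)$ is $0$ or within $C_0$ of $3k/4$. Hence the segment contains a point at which $a\equiv3k/8$ or $a\equiv5k/8$. For large $k$, this point is at distance more than $C_1$ from $\ell$, $\wt V$ and $\wt W$. It is therefore within $C_1$ of both $\wt X\cup\wt X'$ and $\wt Y$. But $b\equiv k/2$ on the first set and $b\equiv0$ on the second. For large $k$ this contradicts the Lipschitz bound on $b$.\qed

\medskip
Fix such a $k$. Let $E$ be the set of elements of $G_1$ which carry some member of $\mathcal Y$ to a wall meeting a member of $\mathcal W$. Then $\langle g\rangle E\langle g\rangle=E$, and $1\notin E$ by the claim.

The family $\mathcal X$ consists of finitely many $\langle g\rangle$-orbits. The walls which meet a given wall fall into finitely many orbits under its stabilizer in $G_1$. It follows that $E$ is a finite union of sets of the form
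$$\langle g\rangle\,\Stab(\wt X')\,\Stab(\wt W)\ g_0\ \Stab(\wt Y)\,\Stab(\wt V)\,\Stab(\wt X)\,\langle g\rangle,$$
where $g_0\in G_1$ and the factors $\Stab(\wt V)\Stab(\wt X)$ may be absent. By Theorem \ref{thm-sep}, some normal subgroup $\Lambda$ of finite index in $G_1$ is disjoint from $E$. Then $G'=\langle g\rangle\Lambda$ is also disjoint from $E$.

Put $M'=\HH/G'$, and let $V,W,X,Y$ be the images of the four families. The three inclusions in (2) hold by construction, and $Y\cap W=\emptyset$ because $G'\cap E=\emptyset$.

Take a point of $\ell$ at which $b\equiv k/4$. Let $*$ be its image, and let $\gamma$ be the image of the arc of $\ell$ from this point to its translate by $g$. The bounds on $a$ and $b$ along $\ell$ give (3), for $k$ large.

Finally, let $X_1$ be the first component of $X$ met by $\gamma$. The class $\beta$ vanishes on $\pi_1X_1$. The class $\alpha$ does not, since otherwise this quasi-Fuchsian surface group would lie in the fiber group of $\alpha+\beta$, necessarily with finite index. To obtain $\lambda$, follow $\gamma$ until just before $X_1$, go around a loop parallel to $X_1$ on which $\alpha$ is positive, and return.\qed

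\subsubsection{The cover associated to a trajectory.}
Let $p$ be a trajectory of a clock system, and put $\Omega=D\times\Z$. The two coordinates of a point of $\Omega$ are called its \textbf{sheet} and its \textbf{time}. Define permutations of $\Omega$ by
$$t(d,n)=(d,n+1),\qquad v(d,n)=(\sigma_nd,n+1),\qquad w(d,n)=(cd,n),$$
$$y(d,n)=(rd,n+1)\ \text{ if }d\neq o,f,\qquad y(f,n)=(o,n),\qquad y(o,n)=(f,n+1).$$
Let $x$ be the involution which exchanges $(o,n)$ and $(p_n,n)$ for every $n$. Let $x'$ be the involution which exchanges $(o,n)$ and $(\sigma_{n-1}p_{n-1},n)$ for every $n$. With the usual composition of maps, we have
\begin{equation}\label{eq-rel}
ty=yt,\qquad tw=wt,\qquad vy=yv,\qquad vx=x'v,\qquad wx'=xw.
\end{equation}
The first two relations are immediate. The third follows from $\sigma_{n+1}r=r\sigma_n$, and from the fact that $v=t$ on the sheets $o$ and $f$. The last two express the recursion which defines $p$.

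Label the surfaces of Lemma \ref{lm-config} as follows, giving the identity label to $A'\setminus W$ and $B'\setminus X$.
$$\begin{array}{c|ccccccc}
\text{surface}&A\setminus V&V&W&B\setminus Y&Y&X\cap M^-&X\cap M^+\\ \hline
\text{label}&t&v&w&t&y&x&x'
\end{array}$$
Cut $M'$ along $A\cup A'\cup B\cup B'$ into chambers, and take one copy of each chamber for each point of $\Omega$. Across a piece of surface labelled $\eta$, glue the copy $\omega$ on the negative side to the copy $\eta(\omega)$ on the positive side.

There are no triple points. By Lemma \ref{lm-config} (2), the condition for the gluing to close up around a double curve is either trivial or one of the relations (\ref{eq-rel}). We have therefore built a covering $M_\Omega\to M'$ with fiber $\Omega$.

Let $\Pi\geq3$ be a multiple of $h$ which is a period of both $(\sigma_n)$ and $(p_n)$. All the labels commute with $t^\Pi$, so taking time modulo $\Pi$ gives a finite cover of $M'$. Let $\wh M$ be its component containing the point $(*,(o,0))$. A hat will denote preimages in $\wh M$.

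The loop $\lambda$ meets only the labels $t$, $v$, $w$ and the identity. So its lift from $(*,(o,n))$ ends at $(*,(o,n+h))$. These lifts, for $n\in h\Z$, form a line $\wt\lambda$ in $M_\Omega$, which projects to a loop in $\wh M$.

Let $\wh Y^-$ be the part of $\wh Y$ which has the sheet $f$ on its negative side, and $\wh Y^+$ the part which has the sheet $f$ on its positive side. The surfaces which cross $Y$ have labels $t$, $v$ or the identity, and these preserve the sheet $f$. Hence $\wh Y^-$ and $\wh Y^+$ are unions of components of $\wh B$. Put $\wh B^+=\wh B\setminus\wh Y^-$; it contains $\wh Y^+$.

A positive crossing of $\wh A$ or of $\wh B^+$ increases time by $1$, and the other crossings do not change it. So the total change of time along a loop is given by the class
$$T=[\wh A]+[\wh B^+]\in H^1(\wh M;\Z).$$
This class is positive on the projection of $\wt\lambda$, and it lies in $\cone$ by Lemma \ref{lm-tight}. The component of $M_\Omega$ which contains $\wt\lambda$ is the cover of $\wh M$ with group $\ker T$.

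\subsubsection{Position of the class $T$ in the fibered cone.}

\begin{lm}\label{lm-position}
If $p$ never visits $f$, then $T$ is in the interior of $\cone$. If $p_n=f$ for some $n\in h\Z$, then $T$ is on the boundary of $\cone$.
\end{lm}

\pf{Lemma \ref{lm-position}}
Suppose that $p$ never visits $f$. As every $\sigma_n$ fixes $f$, the involutions $x$ and $x'$ fix the sheet $f$. So the only labels which may fail to preserve this sheet are $y$ and $w$.

Let $\wh W^-$ and $\wh W^+$ be the parts of $\wh W$ which have the sheet $f$ on their negative and positive sides respectively. Since $W$ is disjoint from $Y$, they are unions of components of $\wh A'$. Taking the boundary of the union of all the chambers of sheet $f$, we get
$$[\wh Y^-]+[\wh W^-]=[\wh Y^+]+[\wh W^+].$$
Every component of $\wh A'$ or of $\wh B$ has its class in $\cone$, by Lemma \ref{lm-tight}, and $[\wh A']=[\wh A]$. Hence
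$$[\wh Y^-]\ \preceq\ [\wh Y^+]+[\wh W^+]\ \preceq\ [\wh B^+]+[\wh A']\ =\ T.$$
It follows that $[\wh A]+[\wh B]=T+[\wh Y^-]\preceq2T$. The class $[\wh A]+[\wh B]$ is interior, so $T$ is interior too.

Suppose now that $p_n=f$ with $n\in h\Z$. The point $(*,(o,n))$ lies on $\wt\lambda$, so its image is in $\wh M$. By Lemma \ref{lm-config} (3), following $\gamma$ applies $x$ and then $y$:
$$(o,n)\ \longmapsto\ (f,n)\ \longmapsto\ (o,n).$$
Thus $\gamma$ has a closed lift in $\wh M$ on which $T$ vanishes. This lift is freely homotopic to a closed orbit. By Fried's theorem, $T$ is not in the interior of $\cone$.\qed

\subsubsection{The level surfaces.}
For $m\in h\Z$, let $S_m\subset M_\Omega$ be the frontier of the union of the chambers of time at most $m$. Around a double curve, the times of the four chambers are, in cyclic order,
$$(n,n,n,n),\qquad(n,n,n+1,n+1)\qquad\text{or}\qquad(n,n+1,n+2,n+1).$$
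So $S_m$ is a closed embedded surface, cooriented by increasing time. The part of it which lies over $\wh M$ projects homeomorphically, once the corners are rounded, to a union of components of the oriented sum of $\wh A$ and $\wh B^+$. This sum is tight by Lemma \ref{lm-tight}.

The line $\wt\lambda$ has algebraic intersection number $1$ with $S_m$. Some component of $S_m$ thus has non-zero intersection number with $\wt\lambda$. Its projection has the same intersection number with the projection of $\wt\lambda$, so it is non-trivial in $H_2(\wh M)$ and has negative Euler characteristic.

Let $\Sigma_m$ be any component of $S_m$ which meets $\wt\lambda$ and has negative Euler characteristic. It is $\pi_1$-injective by Lemma \ref{lm-tight}, and its group lies in $\ker T$.

If $p$ never visits $f$, then $T$ is fibered by Lemma \ref{lm-position}. The component of $M_\Omega$ containing $\wt\lambda$ is then the product of the fiber with $\R$. A closed connected incompressible surface embedded in such a product is isotopic to the fiber \cite{Wal}. So $\pi_1\Sigma_m=\ker T$ for every $m\in h\Z$, which gives assertion (1) of Proposition C. If $p_n=f$ for some $n\in h\Z$, then $\Sigma_m$ is quasi-Fuchsian by Lemmas \ref{lm-position} and \ref{lm-kernel}. This gives assertion (2).

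It remains to compute a surface word for $\Sigma_m$. Fix a triangulation of $M'$ in which the four surfaces are subcomplexes and to which $\lambda$ is transverse. Label its edges by words in $\Gamma$ which describe the inclusion $\pi_1M'\subset\Gamma$.

The surface $S_m$, and the arcs of $\wt\lambda$ which meet it, lie in the part of $M_\Omega$ of times $|n-m|\leq C$, where $C$ depends only on $M'$ and $\lambda$. This part has $O(|D|)$ tetrahedra. Their gluings involve only the $\sigma_n$ and $p_n$ with $|n-m|\leq C+1$, which are computed from $p_m$ in polynomial time, using repeated squaring for $r^m$. So we can build $S_m$ and select $\Sigma_m$ in polynomial time.

A system of standard generators of a triangulated surface, given by edge loops of polynomial length, can be found in polynomial time \cite{LPVV}. Reading the edge labels along these loops gives $u(p,m)$. This proves Proposition C.\qed

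\begin{rmq}
The algorithm never constructs $\wh M$, whose degree can be exponentially large. That cover is used only to determine the type of $\Sigma_m$.
\end{rmq}

\subsection{Proof of Proposition D: sweepouts in polynomial space.}\label{ss-D}

Fix a triangulation $\mathcal T$ of $M$ having the base point as a vertex, and fix one of its tetrahedra, with the orientation of $M$.

\begin{df}
A \textbf{pattern} of size at most $N$ is a triple $(K,\tau,\zeta)$. Here $K$ is a connected simplicial complex of dimension at most $3$ with at most $N$ vertices, $\tau:K\to\mathcal T$ is simplicial, and $\zeta$ is an integral 2-cycle of $K$ whose coefficients have at most $N$ bits. The \textbf{group} of the pattern is $\tau_*\pi_1K$, which is defined up to conjugacy.

A \textbf{move} of size at most $N$ from $(K,\tau,\zeta)$ to $(K',\tau',\zeta')$ consists of the following data.
\begin{enumerate}
\item A connected complex $J\supset K\sqcup K'$ of dimension at most $3$, with no other vertices, to which $\tau\sqcup\tau'$ extends simplicially.
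\item For the generators of $\pi_1J$ given by a spanning tree and a base vertex in $K$, edge loops of length at most $N$ in $K$ with the same images in $\pi_1M$; and the same data for $K'$.
\item An integral 3-chain $\xi$ of $J$ with $\partial\xi=\zeta'-\zeta$, whose coefficients have at most $N$ bits.
\end{enumerate}
The \textbf{degree} of the move is the coefficient of the fixed tetrahedron in the image of $\xi$.
\end{df}

Patterns and moves have descriptions of length polynomial in $N$. They can be checked in polynomial time, since the word problem of the hyperbolic group $\Gamma$ can.

\begin{lm}\label{lm-sound}
Two patterns joined by a move have conjugate groups. If a closed chain of moves has non-zero total degree, then the group of its patterns is normal in a subgroup of finite index of $\Gamma$.
\end{lm}

\pf{Lemma \ref{lm-sound}}
The first assertion follows from condition (2). For a closed chain with group $H$, glue the complexes $J_i$ cyclically along the complexes $K_i$. This gives a complex $Z$ with a map to $M$. By (2), the image of $\pi_1Z$ is generated by $H$ and one element which normalizes $H$.

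The sum of the chains $\xi_i$ is a 3-cycle of $Z$, whose image is $[M]$ times the total degree. If that degree is non-zero, the map cannot lift to a non-compact cover of $M$. So the image of $\pi_1Z$ has finite index.\qed

\medskip
Let $\Sigma$ be a closed connected oriented surface. Say that a map $F:\Sigma\to M$ is \textbf{$N$-small} if $\Sigma$ has an open cover $\mathcal U$ with at most $N$ members, such that all non-empty intersections of members are contractible, and such that each $F(\overline U)$ lies in the open star of a chosen vertex $\tau(U)$ of $\mathcal T$.

Such a cover gives a pattern with group $F_*\pi_1\Sigma$. We take for $K$ the 3-skeleton of the nerve of $\mathcal U$, and for $\zeta$ a representative of the generator $[\Sigma]$ of $H_2(K;\Z)\cong\Z$. Integer linear algebra can be done in polynomial time \cite{KB}, so $\zeta$ can be chosen with polynomially many bits. We always choose it in this way.

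\begin{lm}\label{lm-complete}
Let $(F_s)_{0\leq s\leq1}$ be a homotopy of $\pi_1$-injective $N$-small maps. Then patterns of $F_0$ and of $F_1$, obtained as above, are joined by a chain of moves whose sizes are bounded by a fixed polynomial in $N$.

Suppose moreover that $F_1\circ\mu=F_0$ for an orientation-preserving homeomorphism $\mu$. Then the chain can be taken to be closed, and its total degree is, up to sign, the degree of the induced map from the mapping torus of $\mu$ to $M$.
\end{lm}

\pf{Lemma \ref{lm-complete}}
A cover, with its vertices $\tau(U)$, which is valid for $F_s$ remains valid for nearby parameters. By compactness we can subdivide $[0,1]$ into consecutive intervals and choose a cover $\mathcal U_i$ valid on the $i$-th one, the first and last covers being prescribed. Let $(K_i,\tau_i,\zeta_i)$ be the corresponding patterns, and let $J_i$ be the 3-skeleton of the nerve of $\mathcal U_i\sqcup\mathcal U_{i+1}$. The two covers are valid at a common parameter, so $J_i$ maps simplicially to $\mathcal T$.

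Consider an edge loop $U_1,\dots,U_l$ in $J_i$. For each $j$, choose a point of $U_j\cap U_{j+1}$ and a member $U'_j$ of $\mathcal U_i$ which contains it. As $U_j$ is connected, $U'_{j-1}$ and $U'_j$ are joined by a chain of at most $N$ members of $\mathcal U_i$ in which consecutive members meet inside $U_j$. The resulting triangles give a homotopy of the loop to a loop of length $O(lN)$ in $K_i$. The same holds for $K_{i+1}$, so condition (2) is satisfied.

The maps from $\Sigma$ to the two nerves given by partitions of unity are linearly homotopic in the nerve of the union. So $\zeta_{i+1}-\zeta_i$ is the boundary of a chain $\xi_i$ in $J_i$, which can be chosen with polynomially many bits \cite{KB}. This gives the chain of moves.

For the second assertion, take the last cover to be the image of the first one under $\mu$, and form $Z$ as in Lemma \ref{lm-sound}. The partitions of unity and the linear homotopies, pushed into the 3-skeleta, define a map from the mapping torus to $Z$. Its composition with $Z\to M$ is homotopic to the map induced by $(F_s)$.

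By the Mayer--Vietoris sequence, the image in $H_3(Z)$ of the suitably oriented fundamental class differs from $\sum\xi_i$ by a sum of 3-cycles of the individual complexes $J_i$. These cycles have degree zero over $M$, because the image of $\pi_1J_i$ is a surface group and so has infinite index.\qed

\begin{lm}\label{lm-small}
\begin{enumerate}
\item A $\pi_1$-injective simplicial hyperbolic surface of genus $g$ in $M$ is $O(g)$-small.
\item A surface word $u$ is represented by a map $F_u$ which is homotopic to a useful simplicial hyperbolic surface through $N$-small maps, with $N$ polynomial in $|u|$. The map $F_u$ has a based pattern whose generating loops and the words $u_i$ can be written in terms of each other, in $\Gamma$, with polynomial length.
\end{enumerate}
\end{lm}

\pf{Lemma \ref{lm-small}}
Choose $\delta>0$ less than a quarter of the injectivity radius of $M$, and such that every set of diameter at most $2\delta$ lies in an open star of $\mathcal T$. In (1), the induced metric is locally CAT$(-1)$, has area $O(g)$, and has no essential loop of length at most $8\delta$. The open $\delta$-balls about a maximal $\delta$-separated set are convex and have convex intersections. Area comparison shows that there are $O(g)$ of them.

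For (2), triangulate the standard $4g$-gon without new vertices. For $z\in\HH$, let $F_{u,z}$ be the map defined by sending the vertices equivariantly to the orbit of $z$, and by coning geodesically on the triangles. Put $F_u=F_{u,z_0}$, where $z_0$ lifts the base point. Its edges have length $O(|u|)$.

The axis of $u_1$ is at distance $O(|u|)$ from $z_0$, since translation lengths in $\Gamma$ are bounded below. Move $z$ along a geodesic from $z_0$ to a generic point of this axis at distance $O(|u|)$. The final map is a useful simplicial hyperbolic surface; the closed geodesic through the vertex ensures that the angle sum is at least $2\pi$.

Throughout this motion the edges have length $O(|u|)$. By convexity of the distance function, the maps are $O(|u|)$-Lipschitz on each standard triangle. So the open stars of a subdivision with polynomially many simplices form a valid cover at every time. The nerve of this cover is the subdivision itself. Its generating loops and the standard generators are expressed in terms of each other with polynomial length.\qed

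\medskip
Call a based pattern of size at most $N$ \textbf{initial for $u$} if its generating loops and the words $u_i$ can be written in terms of each other, in $\Gamma$, with length at most $N$. Its group is then $H(u)$.

\medskip
\noindent\underline{End of the proof of Proposition D.}\nopagebreak

Let $N$ be a sufficiently large polynomial in $|u|$, and consider only patterns and moves of size at most $N$. We show that $u$ represents a virtual fiber if and only if a closed chain of non-zero total degree can be reached by moves from a pattern which is initial for $u$.

If there is such a chain, then $H(u)$ is normal in a lattice by Lemma \ref{lm-sound}. Its limit set is the whole sphere, so it is not quasi-Fuchsian.

Conversely, suppose that $H(u)$ is the fiber group of a finite cover $\wh M$. Lift the useful surface of Lemma \ref{lm-small} to a map $F$ into $\HH/H(u)$, and let $\rho$ generate the deck group of $\HH/H(u)\to\wh M$. There is an orientation-preserving homeomorphism $\mu$ such that $\rho\circ F\circ\mu^{-1}$ is homotopic to $F$. By Theorem \ref{thm-canary}, these two maps are joined by a family of simplicial hyperbolic surfaces. The family induces a homotopy equivalence from the mapping torus of $\mu$ to $\wh M$, and hence a map of non-zero degree to $M$. Lemmas \ref{lm-small} and \ref{lm-complete} now provide the required chains.

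A closed chain of non-zero total degree contains one which repeats no pattern and still has non-zero total degree. The length and the partial degrees of the latter are at most exponential in a polynomial in $|u|$.

A non-deterministic algorithm can therefore proceed as follows. It guesses an initial pattern, and then guesses moves one at a time. At some step it records the current pattern, and from then on it adds up the degrees. It accepts if it returns to the recorded pattern with a non-zero sum. At any moment it stores two patterns, one move, and counters with polynomially many bits. By Savitch's theorem \cite{Sav}, the problem is in PSPACE.\qed

\section{Homotopic surfaces and conjugate subgroups.}\label{s-conj}

\pf{Theorem \ref{thm-conj}}
We use the patterns of Section \ref{ss-D}, with sizes polynomial in $|u|+|u'|$. If a pattern which is initial for $u$ is joined by moves to one which is initial for $u'$, then $H(u)$ and $H(u')$ are conjugate by Lemma \ref{lm-sound}.

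Conversely, suppose that the two groups are conjugate. The useful surfaces given by Lemma \ref{lm-small} are then homotopic after a reparametrization. By Theorem \ref{thm-canary} and Lemmas \ref{lm-small} and \ref{lm-complete}, there is a chain of moves between two initial patterns. It can be guessed one move at a time, so the problem is in PSPACE.

For hardness, apply Propositions B and C to a formula $\Psi$, and put
$$u=u(p,0),\qquad u'=u(p',n_1).$$
The trajectory $p'$ never visits $f$, so $u'$ always represents a virtual fiber. If $\Psi$ is false, then $p=p'$, and $H(u)$ is conjugate to $H(u')$ by Proposition C (1). If $\Psi$ is true, then $H(u)$ is quasi-Fuchsian, so it is not conjugate to $H(u')$.\qed

\pf{Corollary \ref{cor-groups}}
A surface word is in particular a list of generators, so the first two assertions follow from Theorem A and Theorem \ref{thm-conj}. Quasiconvexity is invariant under conjugacy and commensurability. Hence the two subgroups built in the last proof have commensurable conjugates exactly when $\Psi$ is false.\qed

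\end{document}
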